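\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
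\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sh}{\mathsf h}
\newcommand{\sv}{\mathsf v}
\newcommand{\se}{\mathsf e}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title[Physical measures of H\'enon maps]{Physical measures of H\'enon maps realize every ergodic system of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an ergodic automorphism of a standard probability space has finite entropy if and only if it is isomorphic to a physical measure of a polynomial automorphism of the real plane. This settles the realization problem for physical measures, in the polynomial category and in the least possible dimension. The same holds for real analytic diffeomorphisms of any closed surface.

In the polynomial examples the basin contains a wandering Fatou component. More precisely, we exhibit an open set of H\'enon maps with a horseshoe such that every compact connected set of invariant measures is, for a dense subset of these maps, the exact limit set of the empirical measures on such a component. Our perturbations have only eleven parameters, and selecting them imposes part of the itinerary. We make this part negligible by letting the orbits wait near saddles whose periods tend to infinity while their unstable multipliers stay bounded.
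\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction: Background and main results}

This paper shows that every ergodic system of finite entropy can be observed in a polynomial automorphism of the plane. In \S\ref{intro1} we state this as a solution of the realization problem for physical measures. In \S\ref{intro2} we give the more precise result on wandering Fatou components from which it follows. The proof is sketched in \S\ref{intro3}. It rests on the function theory of one complex variable and on classical theorems of Newhouse, Krieger and Sigmund.

\subsection{The realization problem}\label{intro1}
A problem going back to von Neumann \cite{vN32} asks which ergodic automorphisms of a standard probability space occur in smooth dynamics. Finite entropy is necessary \cite{Ku65}. It is also sufficient if any invariant measure is allowed: by Krieger's theorem \cite{Kr70} the system embeds in a full shift, hence in a horseshoe. Such a model says little, because the measure may describe only a set of orbits of zero volume. The classical problem therefore asks for a diffeomorphism preserving a smooth volume; see \cite{AK70} and \cite[\S7]{FK04}. A recent preprint \cite{OAI26} answers it negatively in class $C^\infty$, with a counterexample of zero entropy.

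For dissipative systems, observability is expressed through the \emph{empirical measures}
\[\se_n(\bz):=\frac1n\sum_{t=0}^{n-1}\delta_{f^t(\bz)}\, .\]
The \emph{basin} of a compactly supported invariant probability measure $\mu$ is the set of points $\bz$ such that $\se_n(\bz)\to\mu$ weakly. The measure is \emph{physical} if its basin has positive volume \cite{Yo02}. The best understood physical measures are the ergodic hyperbolic SRB measures, and these are Bernoulli up to a finite period \cite{Le84}. This leaves the dissipative form of the realization problem:

\begin{question}\label{ques}
Which ergodic systems are isomorphic to a physical measure of a smooth, an analytic, or a polynomial diffeomorphism?
\end{question}

For non-invertible maps, Hofbauer and Keller \cite{HK90,HK95} showed that the statistics of almost every orbit of a quadratic polynomial can be very far from those of an SRB measure. For surface diffeomorphisms, Colli and Vargas \cite{CV01} constructed wandering domains with unusual statistics near a homoclinic tangency, and Kiriki and Soma \cite{KS17} found such domains densely in the Newhouse domain. These constructions led to the notion of pluripotency \cite{KNS}. The result closest to Question \ref{ques} is due to Kiriki, Li, Nakano, Soma and Vargas \cite{KLNSV}. For $2\le r<\infty$ they give an open set of $C^r$ surface diffeomorphisms, with a horseshoe on two symbols, in which a small perturbation transfers the statistics of any orbit of the horseshoe to an open set. Together with Krieger's theorem, this realizes the systems of entropy less than $\log 2$ in finite smoothness. The perturbations involve infinitely many independent local corrections, which a family of polynomial maps does not offer.

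We prove that entropy is nevertheless the only obstruction, even for polynomial maps.

\begin{theo}\label{thmA}
An ergodic automorphism of a standard probability space has finite entropy if and only if it is isomorphic to $(f,\mu)$, where $f$ is a polynomial automorphism of $\R^2$ and $\mu$ is a physical measure of $f$.

Moreover $f$ can be taken to be a composition of two generalized H\'enon maps, such that the basin of $\mu$ contains a nonempty open subset of $\R^2$.
\end{theo}

In particular the system of \cite{OAI26}, which has no smooth model preserving a volume, has an observable polynomial model. The dimension is optimal, since homeomorphisms of the line and of the circle have zero entropy. The result also holds in the classical setting of compact manifolds.

\begin{theo}\label{thmB}
Every ergodic automorphism of finite entropy is isomorphic to a physical measure, whose basin has nonempty interior,
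\begin{enumerate}[$(1)$]
\item of a real analytic diffeomorphism of any given closed real analytic surface,
\item of a $C^\infty$ diffeomorphism of any given manifold of dimension at least two.
\end{enumerate}
\end{theo}

\subsection{Prescribed statistics on a wandering Fatou component}\label{intro2}
For $m\ge2$, let $\cH_m$ be the space of maps $h_2\circ h_1$ with
\[h_j(x,y)=(P_j(x)+b_jy,\;x),\qquad P_j\in\R[x],\quad \deg P_j=m,\quad b_j\in\R\setminus\{0\}.\]
These H\'enon maps act on $\R^2$ and on $\C^2$. By a \emph{Fatou component} we mean a component of the interior of the set $K^+\subset\C^2$ of points with bounded forward orbit. It is \emph{wandering} if its iterates are pairwise distinct.

Berger and Biebler \cite{BB23} proved that H\'enon maps can have wandering Fatou components, using perturbations with five parameters. They control the orbits only during a fraction of the time. Accordingly, they show that the limit set of $(\se_n)_n$ contains $t\mu+(1-t)\nu$ for every invariant measure $\nu$ of a horseshoe, where $0<t<1$ and $\mu$ are not prescribed. This gap between their result and the one known in finite smoothness is pointed out in \cite[\S2.2]{KLNSV}.

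The limit set of $(\se_n(\bz))_n$ along a bounded orbit is always compact and connected. We show that there is no other restriction. Let $\cM$ be the space of invariant probability measures of the two-sided shift on $N$ symbols.

\begin{theo}[Main]\label{thmC}
For every sufficiently large odd integer $N$ there are $m\ge 2$ and a nonempty open set $\cU\subset\cH_m$ with the following properties. Each $f\in\cU$ has a real horseshoe, onto which a homeomorphism $\pi_f$ conjugates the shift on $N$ symbols. For every nonempty compact connected set $\cC\subset\cM$, there is a dense set of $f\in\cU$ having a wandering Fatou component $\cF$ such that:
\begin{enumerate}[$(1)$]
\item $\cF\cap\R^2\neq\emptyset$,
\item $\diam f^n(Q)\to0$ for every compact set $Q\subset\cF$,
\item for every $\bz\in\cF$, the limit set of $(\se_n(\bz))_n$ is exactly $(\pi_f)_*\cC$.
\end{enumerate}
\end{theo}

When $\cC$ is a point we obtain a physical measure, which need not be ergodic. When $\cC=\cM$, the empirical measures accumulate on every invariant measure of the horseshoe.

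\begin{remark}
The derivatives of the iterates are locally bounded on $\cF$. So no point of $\cF$ has a positive Lyapunov exponent, although every measure of the horseshoe has one.
\end{remark}

We do not claim that the physical measure in Theorem \ref{thmA} is unique, and the degree $m$ is not explicit. This suggests:

\begin{question}
Can the basin in Theorem \ref{thmA} have full area in $K^+\cap\R^2$?
\end{question}

\subsection{Sketch of the proof and plan of the paper}\label{intro3}
We work near a model made of an affine horseshoe and eleven folds. At a fold, the map acts on the unstable coordinate as $\xi\mapsto\xi^2+p$. Suppose that an orbit visits the folds repeatedly, and is expanded by $1/\sigma_k$ between the visits $k-1$ and $k$. A disc of radius $\gamma_k$ about the $k$-th critical point is carried into the next such disc provided that:
\begin{enumerate}[$(T_1)$]
\item $\gamma_k^2\ll\sigma_{k+1}\gamma_{k+1}$,
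\item the critical value is $\gamma_k^2$-close to the preimage of the next critical point.
\end{enumerate}
This is the mechanism of \cite{CV01,KS17}. Condition $(T_1)$ can be met with $|\log\sigma_k|$ and $|\log\gamma_k|$ of order $(3/2)^k$. Condition $(T_2)$ puts infinitely many constraints on finitely many parameters. For this we use the selection scheme of \cite{BB23}: the most recent constraints are solved exactly, and the corrections decrease so fast that the older ones survive. To keep the corrections small, the itinerary between two visits must begin and end with words dictated by a robust tangency. Their length is of order $|\log\sigma_k|$, and we have no control over their letters. In a uniformly hyperbolic horseshoe the whole time between two visits is also of order $|\log\sigma_k|$. Hence a definite fraction of the time escapes control.

The new ingredient is a way to gain time at almost no cost in expansion. Let $W$ be a long word which expands by $1/\sigma$. Suppose that a fold followed by $W$ sends the critical point back to itself. The return map is then close to
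\[\xi\mapsto\xi^2/\sigma,\]
as in the usual rescaling near a homoclinic tangency \cite{PT93}. It has a fixed point $\xi=\sigma$ with multiplier $2$, however long $W$ is. In the coordinate $\log(\xi/\sigma)$ it is the doubling map, all the way from the scale $\sigma$ to the scale of the horseshoe. So an orbit can come from the horseshoe, repeat $W$ exactly $T$ times and go back, with an expansion at most $C_W6^T$. We call this a \emph{slow passage}.

We insert a slow passage, with $T$ of order $(3/2)^k$, between the two dictated words. These then occupy a fraction $O(1/|W|)$ of the time. Now $W$ is replaced, very rarely, by longer and longer words with the desired statistics; compare the use of periodic orbits in \cite{HK90}. Ten parameters maintain the constraints $(T_2)$, while the eleventh prepares the next word $W$.

In Section \ref{sec:model} we define the model and state our result about it, Theorem \ref{main}. In Section \ref{sec:examples} we deduce Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}. The slow passages are constructed in Section \ref{sec:slow}, and the parameter is selected in Section \ref{sec:selection}. Section \ref{sec:proof} completes the proof of Theorem \ref{main}.

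\section{The geometric model}\label{sec:model}

We write $\D(z,r)$ for the open disc and put $\D:=\D(0,1)$. The spaces $\C^n$ carry the maximum norm, and functions carry the supremum norm. If $\Omega=B(q,\rho)$ is a polydisc, then $\alpha\Omega:=B(q,\alpha\rho)$. A holomorphic map is \emph{real} if it commutes with complex conjugation.

\subsection{Admissible families}
Let $N$ be an odd integer larger than a suitable absolute constant, and put
\[\lambda:=N^{-41},\qquad g:=\frac{\lambda}{10},\qquad A:=\frac{N}{1-g},\qquad r:=\frac{g}{4N}\, .\]
We use the \emph{horseshoe letters} $a\in\cA:=\{a\in\Z:|a|\le (N-1)/2\}$ and eleven \emph{fold letters} $\ast_0,\dots,\ast_{10}$. To them we attach the discs
\[D_a:=\D\Big(c_a,\frac{1-g/2}{N}\Big),\quad c_a:=\frac{2a}N,\qquad\qquad D_{\ast_i}=\Delta_i:=\D(\zeta_i,r),\quad \zeta_i:=\frac{2i+1}N\, .\]
Their closures are pairwise disjoint and lie in $\D$. Let $\cD$ be the union of the products of these discs with $\D$. For $p=(p_0,\dots,p_{10})\in\C^{11}$, the \emph{model map} $f^\circ_p:\cD\to\C^2$ is
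\begin{equation}\label{model}
\begin{aligned}
f^\circ_p(x,y)&:=\big(A(x-c_a),\;c_a+\lambda y\big)&&\text{on } D_a\times\D,\ a\in\cA,\\
f^\circ_p(\zeta_i+\xi,y)&:=\big(\xi^2+\lambda y+p_i,\;\zeta_i+\lambda y+\xi^2-A\xi\big)&&\text{on }\Delta_i\times\D.
\end{aligned}
\end{equation}
It factors as $h_2\circ h_1$, with $h_1(x,y)=(\phi^\circ(x)+\lambda y,x)$ and $h_2(x,y)=(\psi^\circ_p(x)+Ay,x)$, where
\begin{equation}\label{factor}
\begin{aligned}
\phi^\circ&=c_a\ \text{ on }D_a,&\quad \phi^\circ(\zeta_i+\xi)&=\zeta_i+\xi^2-A\xi\ \text{ on }\Delta_i,\\
\psi_p^\circ&=-Ac_a\ \text{ on }\D(c_a,3\lambda),&\quad \psi_p^\circ(\zeta_i+\xi)&=\xi-A\zeta_i+p_i\ \text{ on }\D(\zeta_i,3\lambda).
\end{aligned}
\end{equation}
Indeed the first coordinate of $h_1$ stays within $2\lambda$ of $c_a$ or $\zeta_i$.

We fix $\tau>0$ small in terms of $N$, and then $\eps>0$ small in terms of $N$ and $\tau$. Put $\cP:=B(0,\tau)\subset\C^{11}$. The constants $C$, $C_0$ and those in $O(\cdot)$ depend only on $N$ and $\tau$.

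\begin{definition}
A family $(f_p)_{p\in\cP}$ is \emph{admissible} if $(p,\bz)\mapsto f_p(\bz)$ is holomorphic and real on a neighborhood of $\cP\times\overline\cD$, and $\|f_p-f_p^\circ\|_{C^2(\overline\cD)}<\eps$ for every $p\in\cP$.
\end{definition}

We fix an admissible family and often omit $p$ from the notation. On $\Delta_i\times\D$ we write $f_p=(F_1,F_2)$. This map is $C$-Lipschitz and takes its values in $\D(0,1/2)^2$.

\subsection{Passages}
An orbit segment $\bz_0,\dots,\bz_n$ \emph{follows} the word $\omega_0\cdots\omega_{n-1}$ if $\bz_t\in D_{\omega_t}\times\D$ for $t<n$ and $\bz_n\in\D^2$. We describe such segments in cross coordinates, as in \cite{Sh67,HO95,PY01}. The next lemma is a standard consequence of the Schwarz lemma and the implicit function theorem.

\begin{lemma}\label{fix}
Let $U\subset\C$ be a bounded convex domain and let $\Phi:U\to U$ be holomorphic with relatively compact image. Then $\Phi$ has a unique fixed point, and $|\Phi'|<1$ at this point. The fixed point depends holomorphically on holomorphic parameters, and it is real if $\Phi$ is real.
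\end{lemma}

\begin{definition}
Let $\Omega\subset\cP$ be a polydisc with real center. A \emph{chart} over $\Omega$ is a real holomorphic family of maps $\kappa:U\times V\to\D^2$, $p\in\Omega$, where $U,V\subset\C$ are bounded convex domains symmetric about $\R$. The \emph{standard chart} is the identity of $\D^2$.

A \emph{passage} over $\Omega$ from $\kappa$ to a chart $\kappa':U'\times V'\to\D^2$, with \emph{itinerary} $\omega$, is a real holomorphic family of maps $(X,Y):U'\times V\to U\times V'$, $p\in\Omega$, such that:
\begin{itemize}
\item for each $p$, the image of $X$ is relatively compact in $U$,
\item the orbit of $\kappa(X(x',y),y)$ follows $\omega$ and ends at $\kappa'(x',Y(x',y))$.
\end{itemize}
The passage is \emph{standard} if both charts are standard. We write $\partial_1X$ and $\partial_2X$ for the derivatives of $X$ in its first and second arguments.
\end{definition}

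For a standard passage, each map $X(\cdot,y)$ is univalent, because the initial point of an orbit determines $x'$.

\begin{lemma}\label{product}
Let $(X_1,Y_1)$ be a passage from $\kappa$ to $\kappa'$ and let $(X_2,Y_2)$ be a passage from $\kappa'$ to $\kappa''$. There is a passage $(X,Y)$ from $\kappa$ to $\kappa''$, called their \emph{product}, whose itinerary is the concatenation of the two itineraries. It satisfies
\[|\partial_1X(x'',y)|\ge\tfrac12\,|\partial_1X_1(x',y)|\cdot|\partial_1X_2(x'',y')|,\]
where $x'=X_2(x'',y')$ and $y'=Y_1(x',y)$.
\end{lemma}
\begin{proof}
Let $x'$ be the fixed point of $x'\mapsto X_2(x'',Y_1(x',y))$ given by Lemma \ref{fix}. Put $y':=Y_1(x',y)$, $X:=X_1(x',y)$ and $Y:=Y_2(x'',y')$. This is a passage. We have
\[\frac{\partial x'}{\partial x''}=\frac{\partial_1X_2}{1-\partial_2X_2\cdot\partial_1Y_1}\, ,\]
and the denominator has modulus less than $2$ by Lemma \ref{fix}.
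\end{proof}

\begin{lemma}\label{words}
Each word $w\in\cA^n$, $n\ge 1$, is the itinerary of a standard passage $(X_w,Y_w)$ over $\cP$ with the following properties.
\begin{enumerate}[$(1)$]
\item Every segment $\bz_t=(x_t,y_t)$, $0\le t\le n$, which follows $w$ satisfies $x_0=X_w(x_n,y_0)$ and $y_n=Y_w(x_n,y_0)$. So these segments are parametrized by $(x_n,y_0)\in\D^2$.
\item In this parametrization,
\[N^{-2(n-t)}\le\Big|\frac{\partial x_t}{\partial x_n}\Big|=\Big|\frac{\partial \bz_t}{\partial x_n}\Big|\le N^{-(n-t)},\qquad \Big|\frac{\partial \bz_t}{\partial y_0}\Big|\le N^{-40t}.\]
Moreover $\partial_1X_w>0$ when all the variables are real.
\item We have $|X_w(x,y)-X_w^\circ(x)|\le\eps$ and $|Y_w(x,y)-Y^\circ_w(y)|\le2\eps$. Here $X_w^\circ$ and $Y_w^\circ$ are the affine contractions given by the model, and they do not depend on $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f_p=f_p^\circ+(R_1,R_2)$. A point $(x,y)\in D_a\times\D$ is sent to a point with first coordinate $x'\in\D$ if and only if
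\[x=c_a+\big(x'-R_1(x,y)\big)/A.\]
As a function of $x$, the right side maps $D_a$ into $\D(c_a,(1+\eps)/A)\Subset D_a$. Lemma \ref{fix} gives a unique solution $X_a(x',y)$. The second coordinate $Y_a$ of the image lies in $\D(c_a,2\lambda)$. Taking products defines $(X_w,Y_w)$, and (1) follows from the uniqueness of the fixed points.

The entries of $Df_p$ are $\eps$-close to those of $\mathrm{diag}(A,\lambda)$. Hence the cone $\{|\dot y|\le|\dot x|\}$ is forward invariant. In this cone, each iterate multiplies $\dot x$ by a number which is $2\eps$-close to $A$, and so has modulus in $[N,N^2]$. The vector $\partial\bz_0/\partial x_n$ is horizontal, which gives the first estimate of (2) and the positivity. The vector $\partial \bz_n/\partial y_0$ is vertical. So $\partial\bz_t/\partial y_0$ satisfies $|\dot x|\le|\dot y|$ at all times, and each iterate multiplies its norm by at most $\lambda+2\eps\le N^{-40}$.

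For (3), compare with the model segment $(x_t^\circ,y_t^\circ)$ having the same $(x_n,y_0)$. Then $|x_t-x_t^\circ|\le(|x_{t+1}-x_{t+1}^\circ|+\eps)/A$ and $|y_{t+1}-y_{t+1}^\circ|\le\lambda|y_t-y_t^\circ|+\eps$.
\end{proof}

Let $s=s_0s_1\cdots$ and $u=\cdots u_{-2}u_{-1}$ be a right-infinite and a left-infinite word in $\cA$. Denote by $s|_n$ the first $n$ letters of $s$, and by $u|_n$ the last $n$ letters of $u$. By Lemma \ref{words}, the limits
\[\sv_s:=\lim_n X_{s|_n}(0,\cdot),\qquad \sh_u:=\lim_nY_{u|_n}(\cdot,0)\]
exist, are holomorphic in all the variables, and map $\D$ into $\D$. They are within $\eps$ and $2\eps$ of constants independent of $p$. The same lemma gives the following for any standard passage $(X,Y)$ and all $x,y\in\D$:
\begin{equation}\label{prefix}
\begin{aligned}
\|X(x,\cdot)-\sv_s\|&\le2N^{-n}&&\text{if its itinerary begins with }s|_n,\\
\|Y(\cdot,y)-\sh_u\|&\le2N^{-40n}&&\text{if its itinerary ends with }u|_n.
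\end{aligned}
\end{equation}
Likewise, each $\omega\in\cA^\Z$ determines a point $\pi_p(\omega)$ such that
\begin{equation}\label{shadow}
|\bz_0-\pi_p(\omega)|\le4N^{-j}\quad\text{whenever }\bz_{-j},\dots,\bz_j\text{ follows }\omega_{-j}\cdots\omega_{j-1}.
\end{equation}
For real $p$, the map $\pi_p$ conjugates the shift to $f_p$ on a horseshoe $\Lambda_p\subset\R^2$. The real graphs $x=\sv_s(y)$ and $y=\sh_u(x)$ are its local stable and unstable manifolds.

\subsection{Critical data and tangencies}
A \emph{flat curve} is a holomorphic map $\D\to\D$ which is within $3\eps$ of a constant. Given flat curves $\sh,\sv$ and a fold $\Delta_i$, we put
\[G(x):=F_1(x,\sh(x))-\sv\big(F_2(x,\sh(x))\big),\qquad x\in\Delta_i.\]
This function measures the position of the image of the graph $y=\sh(x)$ relative to the graph $x=\sv(y)$. Since $|F_2|<1/2$, the Cauchy inequality shows that
\begin{equation}\label{lipG}
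F_1-\sv\circ F_2\ \text{ is $C$-Lipschitz on }\Delta_i\times\D.
\end{equation}

\begin{lemma}\label{fold}
The function $G$ has a unique critical point $z$ in $\D(\zeta_i,r/2)$. Put $\cV:=G(z)$.
\begin{enumerate}[$(1)$]
\item If $\sh,\sv$ are within $3\eps$ of the constants $h_0,v_0$, then $|z-\zeta_i|\le C\eps\le r/4$ and $\cV=p_i+\lambda h_0-v_0+O(\eps)$.
\item On $\D(\zeta_i,r/2)$ we have $G(x)=\cV+\theta(x)(x-z)^2$, with $\theta$ holomorphic and $|\theta-1|\le10^{-3}$.
\item There is $C_0\ge1$ such that for any other pair $(\tilde\sh,\tilde\sv)$ of flat curves,
\[|z-\tilde z|+|\cV-\tilde\cV|\le C_0\big(\|\sh-\tilde\sh\|+\|\sv-\tilde\sv\|\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{model}, $G(x)=(x-\zeta_i)^2+p_i+\lambda h_0-v_0+\mathcal E(x)$ with $|\mathcal E|\le5\eps$ on $\Delta_i$. So $\mathcal E'$ and $\mathcal E''$ are $O(\eps)$ on $\D(\zeta_i,r/2)$. Lemma \ref{fix}, applied to $x\mapsto\zeta_i-\mathcal E'(x)/2$, gives $z$ and (1). Taylor's formula gives (2). For (3), let $\delta$ be the sum of the two norms. By \eqref{lipG}, $G-\tilde G=O(\delta)$ on $\Delta_i$. As $\tilde G''$ is close to $2$, we get $|z-\tilde z|\le|\tilde G'(z)-\tilde G'(\tilde z)|=|\tilde G'(z)-G'(z)|=O(\delta)$. The bound on the critical values follows.
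\end{proof}

We call $(z,\cV)$ the \emph{critical data} of $(\sh,\sv)$ at the fold $\Delta_i$. They depend holomorphically on holomorphic parameters, and they are real when $p$, $\sh$ and $\sv$ are real. Two cases play a special role.
\begin{itemize}
\item For infinite words $u,s$, let $\cV_i^{u,s}(p)$ be the critical value of $(\sh_u,\sv_s)$ at $\Delta_i$.
\item For a finite word $W$ in $\cA$, consider the map sending $x'\in\D$ to the critical point of $(Y_W(\cdot,0),X_W(x',\cdot))$ at $\Delta_0$. By Lemma \ref{fix} it has a unique fixed point $z_W(p)$. Let $\cV_W(p)$ be the corresponding critical value.
\end{itemize}

\begin{lemma}\label{lip}
The functions $\cV_i^{u,s}(p)-p_i$ and $\cV_W(p)-p_0$ are $\frac14$-Lipschitz on $\frac12\cP$. If $W$ begins with $s|_n$ and ends with $u|_n$, then $|\cV_W-\cV_0^{u,s}|\le4C_0N^{-n}$.
\end{lemma}
\begin{proof}
By Lemmas \ref{words}(3) and \ref{fold}(1), both functions are holomorphic and within $O(\eps)$ of a constant on $\cP$. For the second one we also use $|z_W-\zeta_0|\le C\eps$. The Cauchy inequality gives the first claim. The second follows from \eqref{prefix} and Lemma \ref{fold}(3).
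\end{proof}

We need Newhouse's theorem on persistent tangencies \cite{Ne79}; see also \cite[Chapters 4 and 6]{PT93}, and \cite[\S2.2]{BB23} for the following localized form.

\begin{theorem}[Newhouse]\label{newhouse}
Let $\Lambda$ be a horseshoe of a $C^2$ surface diffeomorphism $f$, whose stable and unstable thicknesses have product greater than $1$. Let $O\in\Lambda$ be accumulated by $\Lambda$ from both sides along each of its two local invariant manifolds. Suppose that $f(W^u_{\rm loc}(O))$ has a quadratic tangency with $W^s_{\rm loc}(O)$ at a point $T$. Then for every $\tilde f$ sufficiently $C^2$-close to $f$, there are points $O_1,O_2$ in the continuation of $\Lambda$ such that $\tilde f(W^u_{\rm loc}(O_1))$ is tangent to $W^s_{\rm loc}(O_2)$ at a point close to $T$.
\end{theorem}

\begin{proposition}\label{robust}
For every real $p\in\cP$ and every $0\le i\le10$, there are infinite words $u,s$ such that $\cV_i^{u,s}(p)=0$.
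\end{proposition}
\begin{proof}
Extend $\phi^\circ$ and $\psi_0^\circ$ to smooth functions on $\R$. Then $f_0^\circ$ becomes a diffeomorphism of $\R^2$. Its horseshoe is $\mathcal K_{1/A}\times \mathcal K_\lambda$, where $\mathcal K_\vartheta$ is the attractor of the maps $x\mapsto c_a+\vartheta x$, $a\in\cA$. The convex hull of $\mathcal K_\vartheta$ has length $2(1-1/N)/(1-\vartheta)$, and its $N$ images are spaced by $2/N$. Hence the thickness of $\mathcal K_\vartheta$ is
\[\frac{(N-1)\vartheta}{1-N\vartheta}\, .\]
This is at least $1/(2g)$ for $\vartheta=1/A$, and at least $\lambda$ for $\vartheta=\lambda$. The product is at least $5$.

The fixed point $O=(0,0)$ is accumulated from both sides in both directions. Its local unstable and stable manifolds lie in $\{y=0\}$ and $\{x=0\}$. By \eqref{model}, the fold $\Delta_i$ creates a quadratic tangency between them at $(0,\zeta_i)$.

For real $p\in\cP$, the restriction of $f_p$ to the rectangles $\overline\cD\cap\R^2$ extends to a diffeomorphism which is $C^2$-close to $f_0^\circ$, as $\tau$ and $\eps$ are small. Theorem \ref{newhouse} gives $u,s$ such that the function $G$ of $(\sh_u,\sv_s)$ has a multiple zero close to $\zeta_i$. Thus its critical value is zero.
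\end{proof}

\subsection{Statement of the result on the model}
Recall that $\cM$ is the space of shift-invariant probability measures on $\cA^\Z$.

\begin{theorem}[Main]\label{main}
Let $(f_p)_p$ be an admissible family and let $\cC\subset\cM$ be nonempty, compact and connected. For a dense set of real parameters $p\in\frac12\cP$, there is a connected open set $\cB\subset\D^2$ meeting $\R^2$ such that:
\begin{enumerate}[$(1)$]
\item all the points of $\cB$ follow the same infinite word, in which fold letters occur infinitely often, with gaps tending to infinity,
\item $\diam f_p^t(\cB)\to0$ as $t\to\infty$,
\item for every $\bz\in\cB$, the limit set of $(\se_n(\bz))_n$ is $(\pi_p)_*\cC$.
\end{enumerate}
\end{theorem}

This theorem is proved in Sections \ref{sec:slow} to \ref{sec:proof}. We first derive the results of the introduction from it.

\section{Examples of admissible families}\label{sec:examples}

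\subsection{H\'enon maps}
\begin{proof}[Proof of Theorem \ref{thmC}]
Each of the functions $\phi^\circ$, $\psi_0^\circ$ in \eqref{factor} is real and holomorphic near a finite union of disjoint closed discs centered on $\R$. So is the function $\chi_i^\circ$, equal to $1$ on $\D(\zeta_i,3\lambda)$ and to $0$ on the other discs of the domain of $\psi_0^\circ$. Note that $\psi^\circ_p=\psi_0^\circ+\sum p_i\chi_i^\circ$. By Runge's theorem and symmetrization, there are real polynomials $\phi,\psi,\chi_0,\dots,\chi_{10}$ which are as $C^2$-close as we wish to these functions on their closed discs.

Take $m\ge 2$ larger than all their degrees. Let $\cU\subset\cH_m$ be the set of maps whose data $(P_1,b_1,P_2,b_2)$ lie in a small open ball about $(\phi,\lambda,\psi,A)$. For $f\in\cU$, let $f_p$ be obtained by replacing $P_2$ with $P_2+\sum p_i\chi_i$. If the approximations are good enough and the ball is small enough, then $(f_p)_p$ is admissible. Moreover $f_0=f$, and $f_p\in\cU$ for small real $p$. We put $\pi_f:=\pi_0$. By Theorem \ref{main}, the maps having a set $\cB$ as in that theorem are dense in $\cU$.

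Let $f$ be such a map, and let $\cF$ be the Fatou component containing $\cB$. Then (1) holds. The iterates of a H\'enon map are uniformly bounded on compact subsets of $K^+$ \cite{FM89,BS91}, so they form a normal family on $\cF$. Every limit map is constant on $\cB$, hence on $\cF$. This gives (2). In particular all the points of $\cF$ have the same limit set of empirical measures, which gives (3).

Suppose that $\cF$ is not wandering. As $f$ is invertible, $f^j(\cF)=\cF$ for some $j\ge1$. By (2), $|f^{t+j}(\bz)-f^t(\bz)|\to0$ for $\bz\in\cB$. By Theorem \ref{main}(1), there are arbitrarily large $t$ such that $f^t(\bz)$ lies in some $\Delta_i\times\D$ while $f^{t+j}(\bz)$ lies in some $D_a\times\D$ with $a\in\cA$. These sets have disjoint closures, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
A $C^1$ map has finite topological entropy on every compact invariant set. So a physical measure has finite entropy.

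Conversely, take an ergodic automorphism of finite entropy, and a large odd $N$ such that the entropy is less than $\log N$. By Krieger's generator theorem \cite{Kr70}, the automorphism is isomorphic to the shift on $\cA^\Z$ endowed with some $\nu\in\cM$. (In the atomic case $\nu$ is carried by a periodic orbit.) Apply Theorem \ref{thmC} with $\cC=\{\nu\}$ and put $\mu:=(\pi_f)_*\nu$. Then $\pi_f$ is an isomorphism, and the basin of $\mu$ contains the nonempty open set $\cF\cap\R^2$.
\end{proof}

\subsection{Diffeomorphisms of manifolds}
\begin{proof}[Proof of Theorem \ref{thmB}]
Take $N$ and $\nu$ as above. Let $(f_p)_p$ be the polynomial family with data $(\phi,\lambda,\psi+\sum p_i\chi_i,A)$, chosen $\eps/2$-close to the model. The map $f_p$ is obtained by applying in turn the time-one maps of the polynomial vector fields
\[(\log A)\,x\,\partial_x+(\log\lambda)\,y\,\partial_y,\qquad \phi(x/A)\,\partial_y,\qquad \Big(\psi(y)+\sum_i p_i\chi_i(y)\Big)\partial_x .\]
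For $p\in\cP$ and initial points near $\overline\cD$, all the trajectories involved stay in some polydisc $B(0,R)\subset\C^2$.

(2) Work in a chart with coordinates $(x,y,w)\in\R^2\times\R^{n-2}$. Add $-w\cdot\partial_w$ to the first field, and cut the three fields off outside a large ball. For real $p$ we obtain a diffeomorphism of the manifold, equal to $(f_p(x,y),w/e)$ when $(x,y)\in\cD\cap\R^2$ and $|w|<1$. Apply Theorem \ref{main} with $\cC=\{\nu\}$.

(1) Embed the surface $M$ analytically in a Euclidean space \cite{Gr58}, and fix a point of $M$. Choose affine functions $x,y$ which vanish at this point and restrict to local coordinates on $M$. Projecting two constant fields orthogonally onto $TM$, we get analytic vector fields $V_1,V_2$ on $M$ which are independent at this point. Multiply $x$ and $y$ by a large constant. Then the chart covers $B(0,2R)\cap\R^2$, and in this chart $V_1,V_2$ extend to independent holomorphic fields on $B(0,2R)$.

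Every real polynomial field on $B(0,2R)$ can be written $\alpha_1V_1+\alpha_2V_2$, with $\alpha_1,\alpha_2$ real and holomorphic. Truncating their Taylor series gives polynomials in $x,y$, which are analytic functions on all of $M$. So the field is a locally uniform limit on $B(0,2R)$ of extensions of global analytic vector fields on $M$. We approximate in this way the first two fields, the field $\psi(y)\partial_x$ and the fields $\chi_i(y)\partial_x$. Composing the time-one maps gives analytic diffeomorphisms of $M$ for real $p$. Read in the chart, they extend to an admissible family. Apply Theorem \ref{main} with $\cC=\{\nu\}$.
\end{proof}

\section{Slow passages}\label{sec:slow}

The point of the next proposition is that each repetition of $W$ costs only a factor $6$, whatever the length of $W$. The last letter of the itinerary is $2\in\cA$.

\begin{proposition}\label{slow}
There is $n_*$ with the following property. Let $W\in\cA^n$ with $n\ge n_*$. Let $q$ be a real parameter such that $\cV_W(q)=0$ and $\Omega:=B(q,N^{-5n})\subset\frac12\cP$. Then for every $T\ge1$ there is a standard passage $R(W,T)$ over $\Omega$, with itinerary
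\[W\,(\ast_0W)^T\,2,\]
whose first component $X_R$ satisfies $|\partial_1X_R|\ge N^{-5n}\,6^{-T}$ everywhere.
\end{proposition}

We write $(X,Y):=(X_W,Y_W)$ and $z:=z_W(p)$. Throughout this section $p\in\Omega$ and $n$ is large.

\subsection{Normal form for the loop}
For $x\in\Delta_0$ and $x',y\in\D$, put
\[\eta(x,y):=F_2(x,Y(x,y)),\qquad \Gamma(x,x',y):=F_1(x,Y(x,y))-X\big(x',\eta(x,y)\big).\]
If $\Gamma(x,x',y)=0$, then $f_p$ sends $(x,Y(x,y))$ to $(X(x',\eta),\eta)$. Hence the orbit of $(x,Y(x,y))$ follows $\ast_0W$ and ends at $(x',Y(x',\eta))$.

Let $\sigma$ be the value of $\partial_1X(z,\eta(z,0))$ at $p=q$. By Lemma \ref{words}(2), $\sigma$ is a real number in $[N^{-2n},N^{-n}]$. We use the rectangle
\[\Sigma:=\big\{\ell\in\C:\ \log\sigma-2<\operatorname{Re}\ell<\log(100/N),\ |\operatorname{Im}\ell|<2\big\}\]
and the set $\Sigma'$ of its points at distance at least $1/2$ from $\partial\Sigma$.

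\begin{lemma}\label{normal}
For $|\xi|<\sqrt\sigma$, $\ell\in\Sigma$ and $y\in\D$ we have
\[\Gamma(z+\xi,z+e^\ell,y)=\theta\cdot\big(\xi^2-\sigma e^\ell E\big),\]
where $\theta\neq0$ and $E$ is a real holomorphic function of $(p,\xi,\ell,y)$ with $|E-1|\le1/100$.
\end{lemma}
\begin{proof}
Put $x:=z+\xi$, which lies in $\D(\zeta_0,r/2)$, and $\xi':=e^\ell$. The function $\Gamma(\cdot,z,0)$ is the function $G$ which defines $z_W$ and $\cV_W$. By Lemma \ref{lip}, $\cV_W=O(N^{-5n})$ on $\Omega$. By Lemma \ref{words}(2), $Y(x,y)-Y(x,0)=O(N^{-40n})$. So \eqref{lipG} and Lemma \ref{fold}(2) give
\begin{equation}\label{nf1}
\Gamma(x,z,y)=\theta(x)\,\xi^2+O(N^{-5n}),\qquad|\theta-1|\le10^{-3}.
\end{equation}

Next, with $\eta=\eta(x,y)$, the map $X(\cdot,\eta)$ is univalent on $\D(z,1/2)$, and $|\xi'|<100/N$. As $N$ is larger than an absolute constant, Koebe's distortion theorem gives
\begin{equation}\label{nf2}
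\Gamma(x,z,y)-\Gamma(x,z+\xi',y)=X(z+\xi',\eta)-X(z,\eta)=\partial_1X(z,\eta)\,\xi'\,(1+\alpha),
\end{equation}
with $|\alpha|\le10^{-3}$.

The function $\log\partial_1X$ is holomorphic on $\cP\times\D^2$, and its real part is bounded in absolute value by $2n\log N$. So its differential is $O(n)$ on $\frac12\cP\times\D(0,1/2)^2$. By the Cauchy inequality, $z$ is Lipschitz in $p$ and $\eta$ is Lipschitz in $(p,x)$. Also $\eta(x,y)-\eta(x,0)=O(N^{-40n})$. Hence $(p,z,\eta)$ is $O(\sqrt\sigma)$-close to the point at which $\sigma$ was defined, and
\begin{equation}\label{nf3}
\partial_1X(z,\eta)=\sigma\,e^{O(n\sqrt\sigma)}.
\end{equation}

Define $E:=(\xi^2-\Gamma/\theta)/(\sigma\xi')$, where $\Gamma=\Gamma(x,z+\xi',y)$. Since $|\sigma\xi'|\ge e^{-2}N^{-4n}$, the estimates \eqref{nf1}--\eqref{nf3} give
\[\theta E=(1+\alpha)\,e^{O(n\sqrt\sigma)}+O(N^{-n}).\]
As $n\sqrt\sigma\le nN^{-n/2}$, the lemma follows for $n$ large.
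\end{proof}

\subsection{Proof of Proposition \ref{slow}}
Consider the chart
\[\kappa(\ell,y):=\big(z+e^\ell,\;Y(z+e^\ell,y)\big),\qquad(\ell,y)\in\Sigma\times\D.\]
We construct three passages over $\Omega$.

\medskip\noindent\emph{Entrance.} The map $(\ell,y)\mapsto(X(z+e^\ell,y),y)$ is a passage from the standard chart to $\kappa$, with itinerary $W$. The $\ell$-derivative of its first component has modulus at least $N^{-2n}e^{-2}\sigma\ge e^{-2}N^{-4n}$.

\medskip\noindent\emph{Loop.} Given $(\ell,y)\in\Sigma\times\D$, the map $\xi\mapsto\sqrt\sigma\,e^{\ell/2}E^{1/2}$ sends $\D(0,\sqrt\sigma)$ into $\D(0,\sqrt\sigma/2)$. By Lemma \ref{fix} it has a unique fixed point. This point is $\xi=e^{\Theta}$, where
\[\Theta(\ell,y):=\tfrac12\big(\log\sigma+\ell+\log E\big),\qquad |\log E|\le1/50,\]
and $E$ is evaluated at the fixed point. We have
\[\log\sigma-1.01\le\operatorname{Re}\Theta\le\tfrac12\log\sigma,\qquad|\operatorname{Im}\Theta|\le1.01,\]
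so $\Theta$ takes its values in $\Sigma'$. By Lemma \ref{normal}, $\Gamma(z+e^\Theta,z+e^\ell,y)=0$. Therefore $(\Theta,\eta(z+e^\Theta,y))$ is a passage from $\kappa$ to $\kappa$, with itinerary $\ast_0W$.

The holomorphic function $\Theta-\frac12(\log\sigma+\ell)$ is bounded by $1/100$ on $\Sigma\times\D$. By the Cauchy inequality,
\begin{equation}\label{third}
|\partial_\ell\Theta|\ge\tfrac12-\tfrac1{50}>\tfrac13\quad\text{on }\Sigma'\times\D.
\end{equation}

\medskip\noindent\emph{Exit.} Given $(x',y)\in\D^2$, consider the segment which follows $W2$ with $x_{n+1}=x'$ and $y_0=y$. Its point at time $n$ is $(x_n,Y(x_n,y))$, with $x_n\in D_2$. Since $c_2-\zeta_0=3/N$, we have $|x_n-z-3/N|<5/(4N)$. So the principal logarithm $\ell:=\log(x_n-z)$ lies in $\Sigma'$. Thus $(\ell,Y_{W2}(x',y))$ is a passage from $\kappa$ to the standard chart, with itinerary $2$. By Lemma \ref{words}(2), $|\partial\ell/\partial x'|\ge N^{-2}$.

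\medskip
Start with the exit, multiply it on the left $T$ times by the loop, and then once by the entrance. Before each multiplication the first component takes its values in $\Sigma'$, so \eqref{third} applies to every loop. By Lemma \ref{product}, the resulting standard passage satisfies
\[|\partial_1X_R|\ge\tfrac12e^{-2}N^{-4n}\cdot6^{-T}\cdot N^{-2}\ge N^{-5n}6^{-T}.\]
This proves Proposition \ref{slow}.\qed

\section{Selection of the parameter}\label{sec:selection}

We fix $\cC$ as in Theorem \ref{main} and a real parameter $p^*\in\frac12\cP$. Let $0<\rho_0\le1/(400C_0)$ be arbitrarily small, with $\Omega_0:=B(p^*,\rho_0)\subset\frac12\cP$. We will select a parameter in $\Omega_0$. Put
\[n_k:=\lceil(3/2)^k\rceil,\qquad\delta_k:=N^{-n_k},\]
and let $i(k)\in\{1,\dots,10\}$ be congruent to $k$ modulo $10$. We fix $K_0>10$ so large that $\delta_{K_0-10}\le\rho_0^2$ and, for $k\ge K_0$,
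\begin{equation}\label{K0}
2\delta_k\le\eps,\qquad4C_0\delta_k\le1,\qquad\sum_{j\ge k}\delta_j\le2\delta_k.
\end{equation}

\subsection{The target measures}
Endow $\cA^\Z$ with the distance $2^{-\min\{|j|:\,\omega_j\ne\omega'_j\}}$. For a signed measure $\nu$, let $\|\nu\|$ be the supremum of $\int\varphi\,d\nu$ over the $1$-Lipschitz functions $\varphi$ bounded by $1$. This norm induces the weak topology on probability measures.

As $\cC$ is compact and connected, there is a sequence $(\nu_L)_{L\ge1}$ in $\cC$ such that
\begin{equation}\label{nu}
\|\nu_{L+1}-\nu_L\|\to0\quad\text{and the limit set of }(\nu_L)_L\text{ is }\cC.
\end{equation}
Indeed it suffices to concatenate, for $j=1,2,\dots$, finite sequences which are $1/j$-dense in $\cC$ and have steps at most $1/j$, each starting where the previous one ends.

For a finite word $W$ in $\cA$, let $\mu_W$ be the invariant measure on the periodic orbit obtained by repeating $W0$. The periodic measures are dense in $\cM$ \cite{Si74}. Inserting many copies of a suitable periodic word between a given beginning and a given end, we obtain:

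\begin{lemma}\label{sigmund}
Let $\nu\in\cM$. Among the words $W$ with a prescribed beginning and a prescribed end, there are arbitrarily long ones with $\mu_W$ arbitrarily close to $\nu$.
\end{lemma}

\subsection{Chains of passages}
\begin{definition}
A \emph{chain} of order $K$ over $\Omega$ consists of right-infinite words $s^{K_0-1},\dots,s^K$, left-infinite words $u^{K_0},\dots,u^K$, and standard passages $(X_k,Y_k)$ over $\Omega$ for $K_0\le k\le K$. We require that the itinerary $w_k$ of $(X_k,Y_k)$ begin with $s^{k-1}|_{n_k}$ and end with $u^k|_{n_k}$. The word $w_k\ast_{i(k)}$ is called the $k$-th \emph{block}.
\end{definition}

Given a chain, put $\sh_k:=Y_k(\cdot,0)$ and $\sv_K^K:=\sv_{s^K}$. By downward induction on $k$, let
\[(z_k^K,\cV_k^K):=\text{the critical data of }(\sh_k,\sv_k^K)\text{ at }\Delta_{i(k)},\qquad\sv_{k-1}^K:=X_k(z_k^K,\cdot).\]
By \eqref{prefix},
\begin{equation}\label{close}
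\|\sh_k-\sh_{u^k}\|\le2\delta_k,\qquad\|\sv_k^K-\sv_{s^k}\|\le2\delta_{k+1}.
\end{equation}
By \eqref{K0} all these curves are flat. So $z_k^K$ and $\cV_k^K$ are well-defined real holomorphic functions on $\Omega$. Forgetting the last passage gives a chain of order $K-1$.

\begin{lemma}\label{chain}
The following holds on $\Omega$.
\begin{enumerate}[$(1)$]
\item $|\cV_k^K-\cV_{i(k)}^{u^k,s^k}|\le4C_0\delta_k$ for $K_0\le k\le K$.
\item $|z_k^K-z_k^{K-1}|+|\cV_k^K-\cV_k^{K-1}|\le2C_0\delta_K$ for $K_0\le k<K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) follows from \eqref{close} and Lemma \ref{fold}(3). For (2), by the same lemma it suffices to show that $\|\sv_k^K-\sv_k^{K-1}\|\le2\delta_K$. For $k=K-1$ this is \eqref{close}. Assume it for some $k$, so that $|z_k^K-z_k^{K-1}|\le2C_0\delta_K$. By \eqref{prefix} and the Cauchy inequality, $|\partial_1X_k(x,y)|\le4\delta_k$ for $|x|\le1/2$. Hence $\|\sv_{k-1}^K-\sv_{k-1}^{K-1}\|\le8C_0\delta_k\delta_K\le2\delta_K$.
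\end{proof}

\subsection{The induction}
We will choose integers $K_0<K_1<K_2<\cdots$. An index $K$, and the corresponding block, have \emph{level} $L$ if $K_L\le K<K_{L+1}$. During level $L$ we use a slow passage made from a word $W_L$, and we prepare the word $W_{L+1}$.

\begin{proposition}\label{selection}
There are integers $(K_L)_{L\ge1}$, words $(W_L)_{L\ge1}$ in $\cA$, real parameters $(p^K)_{K\ge K_0-1}$ with $p^{K_0-1}=p^*$, and chains of all orders, each extending the previous one, with the following properties. For $L\ge1$ put
\[\rho_L:=N^{-5|W_L|},\qquad\Omega_L:=B(p^{K_L-1},\rho_L).\]
Then for every $L\ge0$ and every $K$ of level $L$:
\begin{enumerate}[$(\mathbf S_1)$]
\item $\rho_{L+1}\le\rho_L/2$, $\ \delta_{K_L-10}\le\rho_L^2$ and $|p^K-p^{K-1}|\le8C_0\delta_K$.
\item The chain of order $K$ is defined over $\Omega_L$. If $L\ge1$, then $|\partial_1X_K|\ge\delta_K^5$ and
\[w_K=s^{K-1}|_{n_K}\ \,W_L(\ast_0W_L)^{n_K}\,2\ \,u^K|_{n_K}.\]
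\item $\cV_{W_{L+1}}(p^K)=0$. For $\max(K_0,K-9)\le k\le K$, the function $\cV_k^K$ vanishes at $p^K$ and is $\frac32$-Lipschitz on $\frac12\Omega_L$.
\item $\|\mu_{W_{L+1}}-\nu_{L+1}\|\le1/(L+1)$. The total length of the blocks of level $L$ is at least $L$ times the total length of the blocks of lower level.
\end{enumerate}
\end{proposition}

Before the proof, note that $(\mathbf S_1)$ and \eqref{K0} give
\begin{equation}\label{motion}
\sum_{K\ge K_L}8C_0\delta_K\le16C_0\rho_L^2<\rho_L/4.
\end{equation}
So the parameters $p^K$ with $K\ge K_L-1$ remain in $\frac14\Omega_L$, and $\Omega_{L+1}\subset\Omega_L$.

\begin{proof}
Choose $s^{K_0-1}$ arbitrarily. Let $K\ge K_0$ have level $L$, and assume that the steps before $K$ have been carried out.

\medskip\noindent\emph{Step 1: the next word.} This step is performed only when $K=K_L$. By Proposition \ref{robust}, there are $u,s$ with $\cV_0^{u,s}(p^{K-1})=0$. By Lemma \ref{sigmund}, there is a word $W_{L+1}$ which begins with $s|_{n_K}$, ends with $u|_{n_K}$, and satisfies
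\[\|\mu_{W_{L+1}}-\nu_{L+1}\|\le\frac1{L+1},\qquad|W_{L+1}|\ge n_*,\qquad\rho_{L+1}\le\rho_L/2.\]
By Lemma \ref{lip},
\begin{equation}\label{newW}
|\cV_{W_{L+1}}(p^{K-1})|\le4C_0\delta_K.
\end{equation}
The lengths of the blocks of level $L$, defined in Step 2, depend only on $|W_L|$ and on their indices. So we can now fix $K_{L+1}>K_L$ so large that $\delta_{K_{L+1}-10}\le\rho_{L+1}^2$ and that $(\mathbf S_4)$ holds.

\medskip\noindent\emph{Step 2: the next passage.} By Proposition \ref{robust}, there are $u^K,s^K$ such that
\begin{equation}\label{newus}
\cV_{i(K)}^{u^K,s^K}(p^{K-1})=0.
\end{equation}
If $L=0$, let $(X_K,Y_K)$ be the passage of the word $s^{K-1}|_{n_K}\,u^K|_{n_K}$.

If $L\ge1$, then $\cV_{W_L}(p^{K_L-1})=0$ by $(\mathbf S_3)$ at the last index of level $L-1$. Also $\Omega_L\subset\Omega_0\subset\frac12\cP$. So Proposition \ref{slow} provides the passage $R(W_L,n_K)$ over $\Omega_L$. Let $(X_K,Y_K)$ be the product of the passage of $s^{K-1}|_{n_K}$, of $R(W_L,n_K)$, and of the passage of $u^K|_{n_K}$. By Lemmas \ref{product} and \ref{words}(2),
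\[|\partial_1X_K|\ge\tfrac14\,\delta_K^4\,\rho_L\,6^{-n_K}\ge\delta_K^5,\]
because $\rho_L\ge\delta_K^{1/2}$ and $N$ is large. This gives $(\mathbf S_2)$.

\medskip\noindent\emph{Step 3: the next parameter.} Let $J:=\{k:\max(K_0,K-9)\le k\le K\}$. The map $k\mapsto i(k)$ is injective on $J$. Define $\mathbf V:\Omega_L\to\C^{11}$ by
\[\mathbf V_0:=\cV_{W_{L+1}},\qquad\mathbf V_{i(k)}:=\cV_k^K\quad(k\in J),\]
and by $\mathbf V_i(p):=p_i-p_i^{K-1}$ for the remaining indices, if there are any.

For $k\in J$ we have $\delta_k\le\delta_{K_L-10}\le\rho_L^2$. By Lemma \ref{chain}(1) and the Cauchy inequality in eleven variables, the function $\cV_k^K-\cV_{i(k)}^{u^k,s^k}$ is Lipschitz on $\frac12\Omega_L$ with constant at most
\[88\,C_0\delta_k/\rho_L\le88\,C_0\rho_L\le1/4.\]
Together with Lemma \ref{lip}, this shows that $\Phi(p):=p-\mathbf V(p)$ is $\frac12$-Lipschitz on $\frac12\Omega_L$. In particular each $\cV_k^K$, $k\in J$, is $\frac32$-Lipschitz there.

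We claim that $|\mathbf V(p^{K-1})|\le4C_0\delta_K$. For $\mathbf V_0$, this is \eqref{newW} if $K=K_L$; otherwise the value is zero by $(\mathbf S_3)$ at $K-1$. For $\cV_K^K$, it follows from \eqref{newus} and Lemma \ref{chain}(1). For $k\in J$ with $k<K$, we have $\cV_k^{K-1}(p^{K-1})=0$ by $(\mathbf S_3)$, and Lemma \ref{chain}(2) applies.

By \eqref{motion}, the closed real ball of radius $8C_0\delta_K$ about $p^{K-1}$ lies in $\frac14\Omega_L$. The contraction $\Phi$ is real, and by the claim it maps this ball into itself. Let $p^K$ be its fixed point. Then $\mathbf V(p^K)=0$, which completes $(\mathbf S_1)$ and $(\mathbf S_3)$.
\end{proof}

\begin{corollary}\label{limit}
The parameters $p^K$ converge to a real parameter $p^\infty\in\bigcap_L\Omega_L$. At $p^\infty$ there are real numbers $z_k,\cV_k$, $k\ge K_0$, such that $(z_k,\cV_k)$ are the critical data of $(\sh_k,X_{k+1}(z_{k+1},\cdot))$ at $\Delta_{i(k)}$, and
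\[|\cV_k|\le28\,C_0\,\delta_{k+10}.\]
\end{corollary}
\begin{proof}
The convergence follows from \eqref{motion}, and $p^\infty\in\frac14\Omega_L$ for every $L$. By Lemma \ref{chain}(2), the numbers $z_k^K(p^\infty)$ and $\cV_k^K(p^\infty)$ converge as $K\to\infty$. By Lemma \ref{fold}(3), their limits are the stated critical data.

By $(\mathbf S_3)$ at $K=k+9$, we have $|\cV_k^{k+9}(p^\infty)|\le\frac32|p^\infty-p^{k+9}|\le24C_0\delta_{k+10}$. By Lemma \ref{chain}(2), $|\cV_k-\cV_k^{k+9}(p^\infty)|\le4C_0\delta_{k+10}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We work at the parameter $p^\infty$ of Corollary \ref{limit}, and we put $f:=f_{p^\infty}$ and $\pi:=\pi_{p^\infty}$. As $p^*$ and $\rho_0$ were arbitrary, it suffices to find the set $\cB$ for this map.

\subsection{The stable domain}
For $k\ge K_1$ put $\gamma_k:=\delta_k^{20}$ and
\[\cB_k:=\big\{(X_k(x,y),y):\ |x-z_k|<\gamma_k,\ |y|<1/2\big\}.\]
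Since $\partial_1X_k$ does not vanish, $\cB_k$ is open. It is connected, it meets $\R^2$, and its points follow $w_k$.

\begin{lemma}\label{inclusion}
For $k$ large, the points of $\cB_k$ follow $w_k\ast_{i(k)}$ and $f^{|w_k|+1}(\cB_k)\subset\cB_{k+1}$. Moreover
\[\diam f^{|w_k|+1+t}(\cB_k)=O(\gamma_k)\quad\text{for }0\le t\le|w_{k+1}|.\]
\end{lemma}
\begin{proof}
The map $f^{|w_k|}$ sends $(X_k(x,y),y)\in\cB_k$ to $(x,Y_k(x,y))$, with $x\in\D(\zeta_{i(k)},r/2)$. Let $(x^+,y^+)$ be the next iterate; then $|y^+|<1/2$. By \eqref{prefix},
\begin{equation}\label{height}
|Y_k(x,y)-\sh_k(x)|\le4\delta_k^{40}.
\end{equation}
As $(3/2)^{10}>40$, Corollary \ref{limit} gives $|\cV_k|=O(\delta_k^{40})$. Hence, by \eqref{lipG} and Lemma \ref{fold}(2),
\[|x^+-X_{k+1}(z_{k+1},y^+)|\le|\cV_k|+2\gamma_k^2+C\delta_k^{40}=O(\delta_k^{40}).\]

The map $X_{k+1}(\cdot,y^+)$ is univalent, and its derivative has modulus at least $\delta_{k+1}^5$ by $(\mathbf S_2)$. By Koebe's one-quarter theorem, the image of $\D(z_{k+1},\gamma_{k+1})$ contains the disc about $X_{k+1}(z_{k+1},y^+)$ of radius
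\[\tfrac14\,\delta_{k+1}^{25}\ge\tfrac14\,N^{-25}\,\delta_k^{37.5}.\]
For $k$ large this disc contains $x^+$. So $x^+=X_{k+1}(x',y^+)$ with $|x'-z_{k+1}|<\gamma_{k+1}$, which proves the inclusion.

As the initial point varies in $\cB_k$, the coordinate $y^+=F_2(x,Y_k(x,y))$ varies by $O(\gamma_k)$. This follows from \eqref{height} and the Cauchy inequality for $\sh_k$. So $(x',y^+)$ ranges over a subset of $\D(0,1/2)^2$ of diameter $O(\gamma_k)$. For $0\le t\le|w_{k+1}|$, the map $(x',y^+)\mapsto f^t(X_{k+1}(x',y^+),y^+)$ is holomorphic from $\D^2$ to $\D^2$. The Cauchy inequality gives the bound on the diameter.
\end{proof}

Fix $k_*\ge K_1$ such that the lemma holds for all $k\ge k_*$, and put $\cB:=\cB_{k_*}$. All its points follow the word
\[\omega:=w_{k_*}\ast_{i(k_*)}w_{k_*+1}\ast_{i(k_*+1)}\cdots\]
and Theorem \ref{main}(2) holds. By $(\mathbf S_1)$,
\begin{equation}\label{lengths}
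|W_L|\to\infty,\qquad\text{and}\qquad n_k\ge10\,|W_L|\quad\text{for $k$ of level }L\ge1.
\end{equation}
By $(\mathbf S_2)$, each fold letter in a block of level $L$ is preceded by at least $|W_L|$ horseshoe letters. This gives Theorem \ref{main}(1).

\subsection{The empirical measures}
Let $\tilde\omega\in\cA^\Z$ be obtained from $\omega$ by replacing each fold letter with $0$ and putting $0$ at the negative positions. Let $S$ be the shift and let $\tilde\se_n$ be the empirical measures of $\tilde\omega$ under $S$.

Fix $j\ge1$. The gaps between fold letters tend to infinity, so the times $t\ge j$ at distance more than $j$ from every fold letter have density one. At these times, \eqref{shadow} gives $|f^t(\bz)-\pi(S^t\tilde\omega)|\le4N^{-j}$ for all $\bz\in\cB$. As $j$ is arbitrary, $\se_n(\bz)-\pi_*\tilde\se_n\to0$ weakly. Theorem \ref{main}(3) therefore follows from the next lemma.

\begin{lemma}
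The limit set of $(\tilde\se_n)_n$ is $\cC$.
\end{lemma}
\begin{proof}
By $(\mathbf S_2)$, a block of index $k$ and level $L$ appears in $\tilde\omega$ as
\[s^{k-1}|_{n_k}\ \,(W_L0)^{n_k}\ \,W_L\,2\ \,u^k|_{n_k}\ \,0.\]
By \eqref{lengths}, there are $O(n_k)$ letters outside the periodic part, and one period has $O(n_k)$ letters. So for any initial segment $I$ of the set of positions of this block,
\[\Big\|\sum_{t\in I}\delta_{S^t\tilde\omega}-|I|\,\mu_{W_L}\Big\|=O(n_k).\]

Let $n$ be a large position lying in the block $k$, of level $L$. Let $t_l$ be the number of positions in $[0,n)$ which belong to blocks of level $l$. Since $\sum_{k'\le k}n_{k'}=O(n_k)$, summing over the blocks gives
\[\Big\|\tilde\se_n-\sum_{l\le L}\frac{t_l}n\,\mu_{W_l}\Big\|=O\Big(\frac{n_k}n\Big).\]
The block $k-1$ has length at least $n_{k-1}|W_{L-1}|$. So the right side is $O(1/|W_{L-1}|)$, which tends to $0$.

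By $(\mathbf S_4)$, the levels $l\le L-2$ have total weight at most $1/(L-1)$. By $(\mathbf S_4)$ and \eqref{nu}, both $\mu_{W_{L-1}}$ and $\mu_{W_L}$ are close to $\nu_L$. Thus $\|\tilde\se_n-\nu_L\|\to0$ as $n\to\infty$, where $L$ is the level of the position $n$. Every large level occurs. So $(\tilde\se_n)_n$ has the same limit set as $(\nu_L)_L$, which is $\cC$ by \eqref{nu}.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
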